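\documentclass{scrartcl}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\Rt}{\mathcal{R}}
\newcommand{\Out}{\operatorname{out}}
\newcommand{\In}{\operatorname{in}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\first}{\operatorname{first}}
\newcommand{\last}{\operatorname{last}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent\emph{Proof.} }{\hfill$\blacksquare$\par\medskip}
\numberwithin{equation}{section}
\title{Dynamic reachability in acyclic planar digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Data structures for reachability in a changing planar digraph are
usually built on separators of size $\sqrt n$, and the best known online
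algorithms spend at least this much time per operation, even if the
graph is acyclic and its embedding is fixed.

We show that acyclic planar digraphs can be handled faster.
Insertions of edges, deletions of edges, and reachability queries for
arbitrary pairs of vertices can be carried out online in expected
amortized time $\Oh(n^{3/7+\epsilon})$ for every $\epsilon>0$.
All answers are correct, and updates may change the embedding.

The large separators are updated only once every $k$ operations.
In between, paths around the deleted edges are found by sampling from a
counting structure.
Planarity ensures that two vertices per deleted edge suffice to
describe these paths.
\end{abstract}

% ------------------------------------------------------------
\section{Introduction}

Let $G$ be a directed graph with $n$ vertices.
The \emph{fully dynamic reachability problem} asks for a data structure
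that can insert an edge, delete an edge, and decide whether there is a
path from a given vertex $u$ to a given vertex $v$.
The problem is online, i.e., each operation has to be completed before
the next one is known.

If $G$ is planar and does not change, it has a reachability oracle of
nearly optimal complexity \cite{TH04}, and the same holds if a single
vertex or edge may fail \cite{IKP21}.
If $G$ is an acyclic plane graph with only one source and one sink, even
updates take logarithmic time \cite{TP90,TT93}.
For arbitrary planar digraphs, Subramanian \cite{SU93} obtained
$\Ot(n^{2/3})$ time per operation, where $\Ot$ hides powers of $\log n$.
Diks and Sankowski \cite{DS07} reduced this to $\Ot(\sqrt n)$ for
updates that respect the embedding.
The problem has recently been revisited by Karczmarz and W{\l}odarczyk
\cite{KW26}, and the bound $\Ot(n^{2/3})$ has been extended to graphs
excluding a fixed minor \cite{PD26}.

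To our knowledge, it has remained open whether an online algorithm can
get polynomially below $\sqrt n$, even for acyclic graphs with a fixed
embedding.
For exact weighted distances the exponent $1/2$ cannot be improved under
a standard conjecture \cite{AD16}, and it is attained offline \cite{DPW22}.
We answer the question for reachability in all acyclic planar digraphs.

The exponent $1/2$ arises because every update is propagated to the
root of a hierarchy of separators.
If we propagate it only up to pieces of size $n/k$ and recompute the
upper levels once every $k$ operations, the amortized cost drops to
about $\sqrt{n/k}$.
The price is that the upper levels describe an outdated graph $B$ that
still contains a set $F$ of up to $k$ deleted edges.

The lower levels provide about $\sqrt{nk}$ paths that are up to date,
too many to be searched for every query.
Instead we \emph{count} those paths whose ends are in a given
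relation, with respect to $B$, to a few given vertices.
Counting allows us to sample a path that enters the set of descendants
of a deleted edge, and the relevant points of entry lie on only two
chains.
This decides reachability in $B-F$ in $\Ot(k^2)$ operations.
The inserted edges call for $\Oh(k)$ such decisions per operation on
average, and balancing $\sqrt{n/k}$ against $k^3$ yields the bound
$\Oh(n^{3/7+\epsilon})$ of Theorem~\ref{th:main}.

Apart from the smaller exponent, the method has the following properties:
\begin{itemize}
  \item the number of sources and sinks is arbitrary,
  \item an update only has to keep the graph planar and acyclic, it need
    not respect an embedding, and
  \item random choices affect only the running time, so operations may
    depend on earlier answers.
\end{itemize}
We do not solve the problem for digraphs with directed cycles.
The obstacle is described in the final section.

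Several of our tools have predecessors.
Labels that meet in a common vertex are due to \cite{CHKZ03}, and
recording first and last positions on separating directed paths is due
to \cite{TH04}.
Separators made of sampled paths appear in \cite{DGHSW25}, and path
decompositions of minor-free graphs are applied to reachability in
\cite{PD26}.
The argument that rarely intersecting random paths produce a forbidden
minor follows \cite{BLR10,BKLLM25}.

% ------------------------------------------------------------
\section{Cluster trees}

From now on, $G$ and $B$ denote acyclic planar digraphs with $\Oh(n)$
vertices.
Paths are directed and may consist of a single vertex.
The vertices of a path $q$ are $q_1,q_2,\ldots$, its ends are $q^-$ and
$q^+$, and $pq$ is the concatenation of paths with $p^+=q^-$.
Due to acyclicity, $pq$ is again a simple path.
We store paths in persistent balanced trees, so concatenating, splitting
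and finding $q_i$ take $\Oh(\log n)$ operations and leave the arguments
intact.
All sets of paths below have size polynomial in $n$.

\begin{definition}[Path graph]
A finite set $H$ of paths in $G$ is called a \emph{path graph}.
Its \emph{nodes} are the ends of these paths, and its \emph{arcs} are
the paths with at least one edge.
A \emph{short walk} is a walk of one to four arcs, directions being
ignored.

We assume that the vertices of each arc are partitioned into at most
five subpaths, called \emph{parts}.
A relation ``$q$ catches $e$'' on the parts is a \emph{catch relation}
if it holds whenever $q$ and $e$ share a vertex.
An arc is caught if one of its parts is.
\end{definition}

A catch relation may also hold for disjoint parts.
This freedom will allow us to evaluate it without traversing the paths.

\begin{definition}[Cluster tree]
A \emph{cluster tree} for $H$ is a rooted tree of sets of nodes, called
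\emph{clusters}, such that the root contains all nodes and the sons of a
cluster are disjoint subsets of it.
Each cluster comes with a set of parts, its \emph{probes}.

A cluster \emph{serves} a short walk if it contains all nodes of the
walk and one of its probes catches an arc of the walk.
The tree \emph{serves} a node $x$ if every short walk starting in $x$ is
served by one of the clusters.
\end{definition}

We construct clusters by growing balls \cite{AW85}.

\begin{lemma}[Carving]
\label{le:carving}
Let $A\subseteq U$ be sets of nodes, let $E$ be a set of arcs with both
ends in $U$, and let $\beta\in(0,1]$.
In $\Oh(\#U+\#E)$ operations we can find disjoint sets $U_i\subseteq U$
and non-empty sets $A_i\subseteq A\cap U_i$ such that
\begin{enumerate}
  \item $U_i$ is spanned by a tree of arcs of $E$ of depth at most
    $R=\Oh(\beta^{-1}\log n)$,
  \item every short walk in $E$ that starts in $A_i$ stays in $U_i$, and
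  \item at most $\beta\,\#A$ nodes of $A$ belong to no $A_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Initially all nodes of $A$ are active.
Pick an active node and consider the undirected balls $D_r$ around it in
the remaining graph.
Let $a_r$ be the number of active nodes in $D_r$ and $e_r$ the number of
remaining arcs incident with $D_r$.
Take the first $r\in\{0,8,16,\ldots\}$ with
$a_{r+8}\leq(1+\beta)a_r$ and $e_{r+8}\leq 2e_r$.
Every failure increases one of the two numbers by a factor of at least
$1+\beta$, so $r=\Oh(\beta^{-1}\log n)$.
Let $U_i:=D_{r+4}$, let $A_i$ consist of the active nodes of $D_r$,
deactivate all nodes of $D_{r+8}$, remove $U_i$ from the graph, and repeat.

The work is proportional to the number of removed nodes and arcs, and
the first and third claim follow from the choice of $r$.
Consider a short walk starting in $x\in A_i$.
If it met a set $U_j$ with $j<i$, then $x$ would have been deactivated
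when the first such set was removed.
So the walk is present when $U_i$ is formed, and it stays in $D_{r+4}$.
\end{proof}

We call $U_i$ \emph{heavy} if $\#U_i>1$ and $\#A_i>\frac56\#A$.
Planarity allows us to get rid of heavy sets.

\begin{lemma}[Probes]
\label{le:probes}
We can choose $\Oh(R^2\log n)$ probes such that carving yields no heavy
set once the caught arcs have been removed from $E$.
The expected number of operations and evaluations of the catch relation
is $\Oh((\#U+\#E)R^2\log n)$.
\end{lemma}
\begin{proof}
We proceed in rounds $i=1,2,3$.
Each round carves the remaining graph and stops if no set is heavy.
Otherwise let $A^i$ be the subset of $A$ assigned to the heavy set, and
let $c_i$ be the root of its tree.
For $a\in A^i$, let $P_i(a)$ consist of the tree arcs between $a$ and
$c_i$ and one fixed tree arc incident with $c_i$.
These at most $R+1$ arcs form a connected subgraph of $G$ that contains
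$a$ and $c_i$.

Let $\gamma:=1/(40(R+1))$.
We sample $\Oh(\gamma^{-1}\log n)$ nodes $a\in A^i$ uniformly, use the
parts of all arcs of the sets $P_i(a)$ as probes, and remove the caught
arcs.
By a union bound, the round has the following property with probability
at least $3/4$:
every remaining arc intersects $P_i(a)$ for fewer than $\gamma\,\#A$
nodes $a\in A^i$.

Assume that two rounds have this property and that the third one finds a
heavy set.
Then $A^1\cap A^2\cap A^3$ has more than $\#A/2$ elements.
Choose $a_1,a_2,a_3$ from it uniformly and independently.
For $i<j$ and $\nu\neq\mu$, the subgraphs $P_i(a_\nu)$ and $P_j(a_\mu)$
intersect with probability at most $2(R+1)\gamma=1/20$.
There are $18$ such pairs, so for some choice none of them intersect.
Joining $c_i$ to $a_\nu$ by a curve in $P_i(a_\nu)$ maps $K_{3,3}$ into
the plane such that edges without a common end have disjoint images.
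No such map exists by the theorem of van Kampen and Flores \cite{MA03}.

If the third round finds a heavy set, we therefore start afresh.
The expected number of attempts is at most two.
\end{proof}

\begin{theorem}[Cluster trees]
\label{th:trees}
Let $H$ be a path graph with a catch relation.
We can construct $\Oh(\log n)$ cluster trees of depth $\Oh(\log n)$
with $\Ot(1)$ probes per cluster, and assign to each node a tree that
serves it.
This takes $\Ot(\#H)$ operations and evaluations of the catch relation
in expectation.
\end{theorem}
\begin{proof}
We start a tree with all nodes, all arcs, and the set $A$ of unassigned
nodes.
To process a triple $(U,E,A)$, we apply Lemma~\ref{le:probes}.
Each $U_i$ with $\#U_i>1$ becomes a son and is processed with $A_i$ and
the remaining arcs that have both ends in $U_i$.
If $\#U_i=1$, its node is assigned to this tree.

By induction and the second claim of Lemma~\ref{le:carving}, a short
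walk starting in $A_i$ is either served by $U$ or an ancestor, or it
consists of remaining arcs within $U_i$.
The latter is impossible if $\#U_i=1$, so assigned nodes are served.

Since no son is heavy, the tree has at most $d=\Oh(\log n)$ levels.
With $\beta:=1/(2d)$, it serves at least half of the previously
unassigned nodes.
Clusters on one level are disjoint, which gives the bound for the work.
\end{proof}

% ------------------------------------------------------------
\section{Labels and compression}

We will assemble a graph from pieces by allowing paths to pass through
more and more vertices.

\begin{definition}[Labeling]
Let $O$ be a set of vertices of $G$.
An \emph{$O$-path} is a path whose inner vertices belong to $O$.
Let $\Out(x)$ and $\In(x)$ be lists of $O$-paths starting and ending in
$x$, respectively, both containing the trivial path.
These lists \emph{connect} $x$ to $y$ if $pq$ is an $O$-path for some
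$p\in\Out(x)$ and $q\in\In(y)$.

They form an \emph{$O$-labeling} if they connect the ends of every
$O$-path.
The labeling is \emph{complete} if $O$ contains all vertices.
\end{definition}

Concatenating the entries of several lists multiplies their lengths.
Cluster trees allow us to make the lists short again.

\begin{lemma}[Compression]
\label{le:compression}
Let $H$ be a path graph of $O$-paths such that each part is contained in
$O$ or is a single vertex outside $O$.
Let $\texttt{reach}(x,y)$ be a procedure that returns an $O$-path from
$x$ to $y$ or fails.
Assume that for all parts $e,q$ contained in $O$ with a common vertex $q_c$,
\begin{equation}\label{eq:reach}
  \texttt{reach}(e^-,q_i) \text{ and } \texttt{reach}(q_j,e^+)
  \text{ succeed for all } j\leq c\leq i.
\end{equation}
Using $\Ot(\#H)$ operations and calls in expectation, we can compute
lists of length $\Ot(1)$ for the nodes of $H$ that connect the ends of
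every $O$-path composed of at most four paths of $H$.
\end{lemma}
\begin{proof}
Let $e,q$ be parts contained in $O$.
If $\texttt{reach}(e^-,q^+)$ succeeds, bisection finds an index $i(e)$
such that $\texttt{reach}(e^-,q_i)$ succeeds for $i=i(e)$, but not for
its predecessor, if there is one.
If $\texttt{reach}(q^-,e^+)$ succeeds, it finds an index $j(e)$ such that
$\texttt{reach}(q_j,e^+)$ succeeds for $j=j(e)$, but not for its
successor, if there is one.
We say that $q$ catches $e$ if both indices exist and $i(e)\leq j(e)$.
A vertex outside $O$ catches only itself.
If $q_c$ lies on $e$, then (\ref{eq:reach}) implies
$i(e)\leq c\leq j(e)$, so this is a catch relation.

We apply Theorem~\ref{th:trees}.
Let $q$ be a probe of a cluster $U$, let $x\in U$, and consider only
arcs with both ends in $U$.

If $q$ is a vertex outside $O$, we add to $\Out(x)$ an $O$-path from $x$
to $q$ composed of arcs, if there is one, and proceed likewise for $\In(x)$.

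Otherwise we consider the $O$-paths that follow arcs from $x$ and stop,
possibly inside an arc, at the first vertex of a part $e$ caught by $q$.
We choose one that minimizes $i:=i(e)$, if any exists, extend it to $q_i$,
and continue along $q$ to each existing index
$2^\ell\lceil i/2^\ell\rceil$, $\ell\geq0$.
The resulting $\Oh(\log n)$ paths are added to $\Out(x)$.
For $\In(x)$ we reverse directions, maximize $j:=j(e)$, and use the
indices $2^\ell\lfloor j/2^\ell\rfloor$.
In both cases, one pass over the arcs in topological order per direction
handles all $x\in U$.

Now let $P$ be a non-trivial $O$-path from $x$ to $y$ composed of at most
four arcs.
It is served by a cluster $U$ with a probe $q$.
If $q$ is a vertex outside $O$, it equals $x$ or $y$, and we are done.
Otherwise the indices chosen for $x$ and $y$ satisfy $i\leq j$.
Let $\ell$ be maximal such that $[i,j]$ contains a multiple of $2^\ell$.
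This multiple is unique, so it appears in both lists.
\end{proof}

% ------------------------------------------------------------
\section{Merging labelings}

In this section we assume that the first and the last vertex of a path
outside $O$ can be found in $\Oh(\log n)$ operations,
cf.\ Remark~\ref{re:ranks}.

\begin{theorem}[Opening vertices]
\label{th:opening}
Let an $O$-labeling of $G$ be given whose lists can be produced in at
most $\lambda$ operations each.
Let $S\subseteq X$ be sets of vertices disjoint from $O$.
In $\#X\,(\lambda\log n)^{\Oh(1)}$ expected operations we can compute a
table that represents an $(O\cup S)$-labeling as follows.
The lists of $x\in X$ are stored and have length $\Ot(1)$.
The lists of any other vertex are obtained from its old lists in
$\Ot(1)$ operations per entry.
\end{theorem}
\begin{proof}
We write $\Out$ and $\In$ for the old lists and $H_0$ for the set of
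all paths in the lists of vertices of $X$.
Cutting an $(O\cup S)$-path at its vertices in $S$ yields $O$-paths.
If such a path joins two vertices of $S$, so does therefore a path of
arcs of $H_0$.
We order $S$ by sorting $H_0$ topologically.

\paragraph{Chains.}
Let $J$ be an interval of $S$.
A \emph{$J$-chain} is a path $q^1p^1\cdots q^mp^m$ with
$q^\nu\in\In(s_\nu)$ and $p^\nu\in\Out(s_\nu)$ for distinct
$s_1,\ldots,s_m\in J$, $m\geq1$, such that all $p^\nu q^{\nu+1}$ are
$O$-paths.
We will construct lists $\mathcal{L}_J$ of $(O\cup J)$-paths that have
length $\Ot(1)$ and connect the ends of all $J$-chains.
They are only needed for the $\Oh(\lambda\,\#J)$ vertices that can be such
ends.

Let $P$ be an $(O\cup J)$-path from $x$ to $y$.
If it avoids $J$, it is an $O$-path.
Otherwise we cut it at its vertices in $J$ and replace each section by
two old list entries.
This yields a path $pCq$ with a $J$-chain $C$.
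In either case, $x$ and $y$ are joined by an $(O\cup J)$-path
\begin{equation}\label{eq:forms}
  pq \quad\text{or}\quad pp'q'q
  \qquad\text{with } p\in\Out(x),\ q\in\In(y),\ p',q'\in\mathcal{L}_J.
\end{equation}
Trying all combinations gives a procedure $\texttt{reach}_J$ that finds
an $(O\cup J)$-path between two arbitrary vertices whenever one exists.
It takes $\Ot(\lambda^2)$ operations.

\paragraph{Recursion.}
For $J=\{s\}$, we store each path of $\In(s)$ and $\Out(s)$ at its other end.
Otherwise we split $J$ into halves $J_1<J_2$ and let
$H:=\mathcal{L}_{J_1}\cup\mathcal{L}_{J_2}$.
A $J$-chain is a $J_1$-chain, a $J_2$-chain, or a $J_1$-chain followed by
a $J_2$-chain, so its ends are joined by an $(O\cup J)$-path composed of
at most four paths of $H$.
We obtain $\mathcal{L}_J$ from Lemma~\ref{le:compression} with $O\cup J$
in place of $O$, where \texttt{reach} tries both $\texttt{reach}_{J_1}$
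and $\texttt{reach}_{J_2}$.

We have to define parts that satisfy (\ref{eq:reach}).
The two ends of an arc of $\mathcal{L}_{J_\nu}$ are parts of their own.
The section from its first to its last inner vertex in $J_\nu$ is a
third part, and the at most two remaining sections lie in $O$.
A part contained in $O\cup J$ therefore either lies in $O$, or it lies in
some $O\cup J_\nu$ and has both ends in $J_\nu$.
A part with ends in $J_2$ cannot meet a part with ends in $J_1$, since
this would give an $(O\cup S)$-path from $J_2$ to $J_1$.
So two intersecting parts lie in the same set $O\cup J_\nu$, and
$\texttt{reach}_{J_\nu}$ satisfies (\ref{eq:reach}) for them.

\paragraph{Final lists.}
We apply Lemma~\ref{le:compression} once more, to
$H:=\mathcal{L}_S\cup H_0$ with $O\cup S$ and $\texttt{reach}_S$,
splitting off only the ends of each arc.
Let $\Out'$ and $\In'$ be the result.
A vertex $x\in X$ receives the list $\Out'(x)$.
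Any other vertex keeps $\Out(x)$ and also receives all
$(O\cup S)$-paths $pp'$ such that $p\in\Out(x)$, $p^+$ is a node of $H$,
and $p'\in\Out'(p^+)$.
Incoming paths are treated likewise.

Consider a path (\ref{eq:forms}) for $J=S$.
We remove $p$ unless $x\in X$, and we remove $q$ unless $y\in X$.
If nothing is left, the old lists connect $x$ to $y$.
Otherwise at most four paths of $H$ are left, and $\Out'$ and $\In'$
connect their ends.
Putting back the removed paths completes the proof.
\end{proof}

We apply this result to a recursive division of a graph $G_0$.
Fix $L\in\mathbb{N}$ and let $K:=n^{1/(7L)}$.
From here on, constants and powers of $\log n$ may depend on $L$, but
exponents of $K$ written as $\Oh(1)$ do not.

A planar graph with $\Oh(n)$ vertices has a tree of subgraphs, called
\emph{pieces}, with the following properties, and it can be computed in
$\Ot(n)$ operations \cite{FR87,KMS13}.
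The root is the entire graph and has level $7L$, the leaves have level
$0$, and each other piece has $\Oh(K)$ sons that partition its edges and
cover its vertices.
There are $\Oh(n/K^i)$ pieces on level $i$.
Each has $\Oh(K^i)$ vertices and $\Oh(K^{i/2})$ \emph{boundary vertices},
i.e., vertices shared with another piece on this level.
The remaining vertices of a piece $t$ form its \emph{interior} $O_t$.
If a vertex is deleted, we remove it from all pieces and keep the tree.

Each piece $t$ receives an $O_t$-labeling.
On level $0$, we simply store all $O_t$-paths.
On a higher level, let $O$ be the union of the interiors of the sons.
Every $O$-path in $t$ lies in one son, so uniting the lists of the sons
gives an $O$-labeling.
We apply Theorem~\ref{th:opening}, where $X$ consists of the boundary
vertices of the sons and $S:=X\cap O_t$.
A vertex outside $X$ belongs to only one son.
By induction, every list of the result can be produced in $\Ot(1)$
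operations, and we can use $\lambda=\Ot(K)$ on the next level.

\begin{remark}[Complexity]
\label{re:piece}
Given the labelings of its sons, the labeling of a piece on level $i$ is
computed in $\Ot(K^{i/2+\Oh(1)})$ expected operations.
\end{remark}

\begin{remark}[Ranks]
\label{re:ranks}
Let the rank of a vertex be the lowest level on which it is interior.
For a piece on level $i$, the set $O$ consists of its vertices of rank
less than $i$.
Storing the maximal rank in each subtree of the trees representing paths
therefore provides the operation assumed at the beginning of this section.
\end{remark}

% ------------------------------------------------------------
\section{Counting routes}

In this section and the next one, $B$ has a complete labeling whose
lists can be produced in $\Ot(1)$ operations.
We write $x\preceq y$ if $B$ contains a path from $x$ to $y$.
This relation can be tested in $\Ot(1)$ operations.

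\begin{definition}[Routes and comparisons]
A \emph{route} is a path in $B$ with a unique serial number.
We denote its ends by $a$ and $b$, where $a\preceq b$.
A \emph{comparison} is one of the four conditions
\begin{equation*}
  x\preceq a,\qquad a\preceq x,\qquad x\preceq b,\qquad b\preceq x
\end{equation*}
for a fixed vertex $x$.
We identify conditions with their indicator functions.
\end{definition}

The labeling expresses a comparison as a disjunction, and the full
inclusion-exclusion formula for it would be too long.
To shorten the formula, we use a result of Le and Wulff-Nilsen
\cite{LW24}, see also \cite{KZ25}:
in a digraph without a $K_h$-minor, the sets $\{x : y\preceq x\}$ have
VC-dimension at most $h-1$.
Its consequence for polynomials is classical \cite{SM97}.

\begin{lemma}[Patterns]
\label{le:patterns}
Let $\mathcal{S}$ be a set of routes, and let $g_1,\ldots,g_m$ be
comparisons.
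Assume that we can count the routes of $\mathcal{S}$ that satisfy any
given set of at most $17$ of them.
Then $m^{\Oh(1)}$ counts and arithmetic operations suffice to find all
values of $(g_1,\ldots,g_m)$ on $\mathcal{S}$ and their multiplicities.
\end{lemma}
\begin{proof}
Among $17$ comparisons, five are of the same kind.
The bound on the VC-dimension, applied with $h=5$ to $B$ or its reverse,
shows that some combination of values of these five never occurs.
The corresponding product of factors $g_\nu$ and $1-g_\nu$ vanishes, so
the product of the five comparisons is an integer combination of
shorter products.
Hence every polynomial in the comparisons can be reduced to degree $16$.

Assume that the values of $(g_1,\ldots,g_i)$ and their multiplicities are
known.
The products of at most $16$ of these comparisons span all functions on
this set of values, so it has $\Oh(i^{16})$ elements.
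Gaussian elimination modulo a fixed prime larger than $\#\mathcal{S}$
expresses the indicator of each value by such products.
Multiplying by $g_{i+1}$ and summing over $\mathcal{S}$ tells us how many
routes with this value satisfy $g_{i+1}$.
\end{proof}

\begin{theorem}[Counting]
\label{th:counting}
A set $\Rt$ of routes can be maintained under insertions and deletions
in expected amortized time $\Ot(1)$ such that the following takes
$\Ot(1)$ operations:
count the routes that have a serial number in a given interval and satisfy
$\Oh(1)$ given comparisons or negated comparisons.
\end{theorem}
\begin{proof}
It suffices to construct a static structure in $\Ot(\#\Rt)$ expected
operations.
Insertions are then handled by the logarithmic method \cite{BS80}, and
deleted routes are inserted into a second structure whose counts are
subtracted.
Negations are removed by expanding the factors $1-g$.

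Let $Y$ be the set of ends of routes, let $T\supseteq Y$ be the set of
ends of paths in the lists of $Y$, and let $H$ consist of the paths in
the lists of $T$.
Each arc is a single part, and $q$ catches $e$ if
$e^-\preceq q_i\preceq e^+$ for some $i$.
This can be tested by bisection.
We apply Theorem~\ref{th:trees}, and for each cluster $U$, each of its
probes $q$, and each $y\in U$ we compute
\begin{align*}
  \first(y,q) &:= \min\{i : y\preceq q_i\}, &
  \last(y,q) &:= \max\{i : q_i\preceq y\},
\end{align*}
with the values $\infty$ and $-\infty$ for empty sets.

\paragraph{Elementary conditions.}
We call a condition on an end $y$ of a route elementary if it prescribes
$y$, or requires $y\in U$ for a cluster $U$, or requires $y\in U$ and
bounds $\first(y,q)$ or $\last(y,q)$ for a probe $q$ of $U$.
A route is associated with $\Ot(1)$ ends, clusters and probes, and hence
with $\Ot(1)$ tuples of them of bounded length.
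We store the routes of each tuple in a range tree of bounded dimension
\cite{BE80}, with the serial number as an additional coordinate.
This allows us to count under $\Oh(1)$ elementary conditions.

\paragraph{Vertices in $T$.}
Let $x\in T$, let $U_0\supseteq\ldots\supseteq U_d$ be the clusters
containing $x$ in the tree assigned to it, and let $U_{d+1}:=\{x\}$.
Let $y\in Y$ lie in the \emph{layer} $U_\ell\setminus U_{\ell+1}$.
If $x\preceq y$, the two vertices are joined by at most two arcs, and
this short walk is served by one of $U_0,\ldots,U_\ell$.
We find
\begin{equation*}
  x\preceq y \iff
  \first(x,q)\leq\last(y,q)
  \text{ for a probe } q \text{ of one of } U_0,\ldots,U_\ell.
\end{equation*}
Within the layer, each condition on the right is elementary, and it is
also the comparison $q_{\first(x,q)}\preceq y$ unless
$\first(x,q)=\infty$.
The relation $y\preceq x$ is treated likewise, and $y=x$ is an
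additional trivial layer.

Given $\Oh(1)$ comparisons with vertices of $T$, we enumerate the
$\Ot(1)$ choices of one layer for each.
A layer is the difference of two elementary conditions, so
Lemma~\ref{le:patterns} applies to the routes with ends in the chosen
layers and a serial number in the given interval.
The values it returns determine the given comparisons.

\paragraph{Arbitrary vertices.}
For $y\in Y$ and any $x$, we have $x\preceq y$ if and only if
$p^+\preceq y$ for some $p\in\Out(x)$ with $p^+\in T$, and likewise in the
other direction.
Every comparison is thus a disjunction of $\Ot(1)$ comparisons with
vertices of $T$, and we apply Lemma~\ref{le:patterns} a second time.
\end{proof}

% ------------------------------------------------------------
\section{Bypassing failures}

Let $F$ be a set of at most $k$ vertices of $B$, called \emph{failures},
and let $\Rt$ be a set of routes in $B-F$, stored as in
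Theorem~\ref{th:counting}.
Given $u,v\notin F$ with $u\preceq v$, we look for a path from $u$ to
$v$ in $B-F$.

Let $[u,v]:=\{x : u\preceq x\preceq v\}$.
We number the failures in $[u,v]$ in topological order as
$f_1,\ldots,f_m$ and let $f_0:=u$.

\begin{definition}[Level and entry]
The \emph{level} of $x\in[u,v]$ is
$\lev(x):=\max\{i : f_i\preceq x\}$.
For $i\geq1$, an \emph{entry} of $f_i$ is a vertex $j\neq f_i$ in
$[f_i,v]$ that has an incoming edge from a vertex $w$ with $u\preceq w$
and $f_i\not\preceq w$.
\end{definition}

\begin{lemma}[Two chains]
\label{le:chains}
No three entries of $f_i$ are pairwise incomparable.
\end{lemma}
\begin{proof}
Assume that $j_1,j_2,j_3$ are, and consider the sets
\begin{gather*}
  \{x : u\preceq x,\ f_i\not\preceq x\},\qquad
  \{x : f_i\preceq x\prec j_\nu \text{ for some } \nu\},\\
  \{x : j_\nu\prec x\preceq v \text{ for some } \nu\}.
\end{gather*}
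They are connected through $u$, $f_i$ and $v$, respectively.
Since the entries are incomparable, the sets are disjoint and contain
none of them.
Each $j_\nu$ has a neighbour in each set, so $B$ has a $K_{3,3}$-minor,
a contradiction.
\end{proof}

The condition $\lev(a)=\ell$ involves up to $k$ negated comparisons, while
Theorem~\ref{th:counting} allows only a bounded number.
A second consequence of planarity closes this gap.

\begin{lemma}[Cyclic intervals]
\label{le:intervals}
Let $M\subseteq[u,v]\setminus\{u\}$ be an antichain.
There is a cyclic order on $M$ in which $\{z\in M : z\preceq a\}$ is an
interval for every $a\preceq v$.
\end{lemma}
\begin{proof}
Choose a tree of paths from $u$ whose leaves are the elements of $M$.
Each of its other vertices is strictly below an element of $M$, and hence
above none.
In a plane drawing of $B$, we contract these vertices to a single vertex
$\rho$ and use the cyclic order of the tree edges at $\rho$.

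Assume that $z,z',w,w'$ appear in this order, with $z,w\preceq a$ and
$z',w'\not\preceq a$.
Paths from $z$ and $w$ to $a$ use only vertices below or equal to $a$,
paths from $z'$ and $w'$ to $v$ use no such vertex, and all four avoid
$\rho$.
We obtain two undirected cycles that cross at $\rho$ and are otherwise
disjoint, which is impossible in the plane.
\end{proof}

We do not know this order, but counting recovers all that we need.
The spanning tree formula used below goes back to Hunter \cite{HU76}.

\begin{lemma}[Level formulas]
\label{le:levels}
For each $\ell\in\{0,\ldots,m\}$, the condition
``$a\in[u,v]$ and $\lev(a)=\ell$'' coincides on $\Rt$ with a signed sum of
products of at most eight comparisons or negated comparisons.
These sums have $\Oh(k)$ terms in total and can be found in $\Ot(k^2)$
operations.
\end{lemma}
\begin{proof}
Let $M_\ell$ be the set of minimal elements of $\{f_\ell,\ldots,f_m\}$, let
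$M_{m+1}:=\emptyset$, and let
$A_\ell:=\{z\in M_{\ell+1} : f_\ell\preceq z\}$.
We have $M_\ell=\{f_\ell\}\cup(M_{\ell+1}\setminus A_\ell)$, so the sets
$A_\ell$ are disjoint.
The condition holds if and only if $f_\ell\preceq a\preceq v$ and no element
$z$ of $M_\ell\setminus\{f_\ell\}$ or of $A_\ell$ satisfies $z\preceq a$.
We treat these two sets in turn and skip empty ones.

Choose any $z_1\in M_\ell\setminus\{f_\ell\}$.
For $z\in M_\ell\setminus\{f_\ell\}$, let $I(z)$ be the set of routes with
$f_\ell\preceq a\preceq v$, $z_1\not\preceq a$ and $z\preceq a$.
Removing $z_1$ turns the cyclic order of $M_\ell$ into a linear one, and by
Lemma~\ref{le:intervals} the sets $I(z)$ on either side of $f_\ell$ are
nested.
Let $z_2$ maximize $\#I(z)$, and let $z_3$ maximize
$\#(I(z)\setminus I(z_2))$.
Then $I(z_2)\cup I(z_3)$ contains all $I(z)$, so it suffices to require
$z_1,z_2,z_3\not\preceq a$.
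Finding these vertices takes $\Oh(k)$ counts.

Now choose $z_0\in A_\ell$.
For the routes with $a\preceq v$ and $z_0\not\preceq a$, let
$Z(a):=\{z\in A_\ell : z\preceq a\}$.
We give each pair in $A_\ell\setminus\{z_0\}$ as its weight the number of
these routes for which it is contained in $Z(a)$, and compute a spanning
tree $\mathcal{T}$ of maximal weight.
A tree has at most $\#Z(a)-1$ edges within a non-empty set $Z(a)$.
By Lemma~\ref{le:intervals}, there is a path that attains this bound for
all routes at once, so $\mathcal{T}$ attains it as well.
For all routes with $a\preceq v$, the expression
\begin{equation*}
  [z_0\not\preceq a]\,\Bigl(1-\sum_{z\in A_\ell\setminus\{z_0\}}[z\preceq a]
  +\sum_{\{z,w\}\in\mathcal{T}}[z\preceq a]\,[w\preceq a]\Bigr)
\end{equation*}
therefore indicates that no $z\in A_\ell$ satisfies $z\preceq a$.
It has $\Oh(\#A_\ell)$ terms and requires $\Oh((\#A_\ell)^2)$ counts.
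Multiplying by the five previous factors and summing the costs over
$\ell$ completes the proof.
\end{proof}

We now construct, for $i=0,\ldots,m$ in this order, antichains
$W_i\subseteq[f_i,v]$ of vertices that are reachable from $u$ in $B-F$,
beginning with $W_0:=\{u\}$.
A vertex $x\in[u,v]$ is \emph{certified} if $w\preceq x$ for some
$w\in W_{\lev(x)}$.
A route is a \emph{candidate} for $i$ if
\begin{equation}\label{eq:candidate}
  a \text{ is certified},\quad \lev(a)<i,\quad f_i\preceq b\preceq v,\quad
  w\not\preceq b \text{ for all } w\in W_i.
\end{equation}
The algorithm is shown in Figure~\ref{fi:test}.

\begin{figure}
\begin{tabbing}
  \textbf{function} \texttt{test}($u$, $v$) : \textbf{boolean};\\
  \textbf{if} $u\not\preceq v$ \textbf{then return false};\\
  Find $f_1,\ldots,f_m$ and the level formulas;\quad $W_0\gets\{u\}$;\\
  \textbf{for} $i=1,\ldots,m$ \textbf{do begin}\\
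  \quad\= $W_i\gets\emptyset$;\\
  \> \textbf{while} there is a candidate for $i$ \textbf{do begin}\\
  \> \quad\= Choose a candidate uniformly at random;\\
  \> \> $j\gets$ its first vertex with $f_i\preceq j$;\\
  \> \> $W_i\gets\{j\}\cup\{w\in W_i : j\not\preceq w\}$\\
  \> \textbf{end}\\
  \textbf{end};\\
  \textbf{return} whether $v$ is certified
\end{tabbing}
\caption{Testing reachability in $B-F$}
\label{fi:test}
\end{figure}

\begin{theorem}[Reachability with failures]
\label{th:test}
If \texttt{test} returns true, $B-F$ contains a path from $u$ to $v$.
If some path from $u$ to $v$ is a concatenation of routes of $\Rt$, it
returns true.
The expected number of operations is $\Ot(k^2)$.
\end{theorem}
\begin{proof}
Let $x$ be certified by $w\in W_i$, where $i=\lev(x)$.
A failure $f_\ell$ on a path from $w$ to $x$ would satisfy
$f_i\preceq w\prec f_\ell\preceq x$, and hence $i<\ell\leq\lev(x)$.
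So there is no such failure, and $x$ is reachable from $u$ in $B-F$.
Since routes avoid $F$, the same holds for every vertex $j$ chosen by
the algorithm.
This proves the first claim by induction.

For the second claim, we follow the concatenation from the certified
vertex $u$.
Consider a route on it whose start $a$ is certified, and let
$i:=\lev(b)\geq\lev(a)$.
If $\lev(a)=i$, then $b$ is certified by the same vertex as $a$.
Otherwise the first three conditions in (\ref{eq:candidate}) hold, so the
fourth is violated when the loop for $i$ ends.
Again $b$ is certified.

Each $j$ is an entry of $f_i$, since $u\preceq a$ and
$f_i\not\preceq a$, and it can be found by bisection.
No $w\in W_i$ satisfies $w\preceq j$, since $j\preceq b$.
So $W_i$ remains an antichain, and Lemma~\ref{le:chains} yields
$\#W_i\leq2$.
With Lemma~\ref{le:levels}, condition (\ref{eq:candidate}) becomes a
signed sum of $\Oh(k)$ products of bounded length.
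We can therefore count the candidates, and sample one by bisection on the
serial numbers, in $\Ot(k)$ operations.

By Lemma~\ref{le:chains} and Dilworth's theorem, the entries $j$ of at
least half of the candidates lie on one chain.
Sort these candidates along the chain.
With probability at least $1/4$, we sample one from the lower half of this
list, median included.
Then it and all later ones satisfy $j\preceq b$, so at least a quarter of
all candidates is eliminated.
Eliminated routes do not become candidates for $i$ again.
The expected number of iterations for each $i$ is thus $\Oh(\log n)$.
\end{proof}

% ------------------------------------------------------------
\section{Updates and queries}

We subdivide every edge by a vertex of its own, so that deleting the edge
amounts to deleting this vertex.
An edge that is inserted again receives a new vertex.
The operations are grouped into \emph{phases} of
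$k:=\lceil n^{1/7}\rceil$ operations, and the phases into \emph{epochs}
of $\Theta(n^{4/7})$ operations.

\paragraph{Start of an epoch.}
Let $G_0$ be the current graph.
We compute its recursive division and the labelings of all pieces.
By Remark~\ref{re:piece}, this takes $\Ot(nK^{\Oh(1)})$ operations.
During the epoch, the pieces only lose vertices.
We keep the labelings on levels $0,\ldots,6L$ up to date at all times.
Pieces on these levels have $\Oh(n^{3/7})$ boundary vertices.

\paragraph{Start of a phase.}
Let $B$ be the current graph, and let $F:=\emptyset$.
The edges of $B$ that were inserted during this epoch are called
\emph{extra edges}.

We recompute the labelings above level $6L$ and obtain a complete
labeling of what is left of $G_0$.
For an extra edge $x\to z\to y$, we let $\Out(z)$ consist of the trivial
path and the paths of $\Out(y)$ preceded by $z$, and we define $\In(z)$
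likewise.
This is an $O$-labeling of $B$, where $O$ contains all vertices but these
$z$, to which we give the rank $7L+1$.
Theorem~\ref{th:opening} turns it into a complete labeling of $B$.
Its tables are retained until the end of the phase, even if newer tables
are computed for some pieces.

We \emph{mark} the ends $x,y$ of all extra edges.
Beginning with the pieces on level $6L$, we repeatedly replace a piece by
its sons if it has more than $n^{3/7}$ marked interior vertices.
This happens $\Oh(n^{1/7})$ times per level, and for large $n$ never on
level $0$.
The resulting $\Oh(Kn^{1/7})$ pieces are called the \emph{front}.
They partition the remaining edges of $G_0$.

The set $\Rt$ consists of the paths $x\to z\to y$ of the extra edges and,
for each piece $t$ of the front, of the paths in the lists of its
boundary vertices and marked vertices, taken from its current
$O_t$-labeling.
We store $\Rt$ as in Theorem~\ref{th:counting}.
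Since $(n/K^i)K^{i/2}\leq n^{4/7}$ for $i\geq6L$, starting a phase takes
$\Ot(n^{4/7}K^{\Oh(1)})$ operations.

\paragraph{Insertions and deletions.}
An inserted edge is put on a list of \emph{pending edges}, and its ends
become \emph{terminals}.
A new terminal is marked, and if it is interior to a piece of the front,
its $\Ot(1)$ routes are added to $\Rt$.

Deleting a pending edge removes it from the list.
For any other edge, we add its subdividing vertex $z$ to $F$.
If it is an extra edge, we remove its route.
Otherwise we recompute the labelings of the pieces on levels
$0,\ldots,6L$ that contain $z$, at most two per level, and replace the
routes of those that belong to the front.
This takes $\Ot(n^{3/7}K^{\Oh(1)})$ amortized operations.

\begin{lemma}[Routes]
\label{le:routes}
All routes are paths in $B-F$.
If $B-F$ contains a path from a terminal $u$ to a terminal $v$, then it
contains one that is a concatenation of routes.
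\end{lemma}
\begin{proof}
The first claim holds since the labelings of the front are up to date.
For the second, cut the path at all marked vertices and all boundary
vertices of pieces of the front.
An interior vertex of such a piece belongs to no other piece of the
front.
Hence each section is an extra edge or an $O_t$-path in a piece $t$ of the
front whose ends are marked or on the boundary of $t$.
In the latter case, we can replace it by two routes.
\end{proof}

\paragraph{Queries.}
Both arguments of a query become terminals, so a phase has at most $2k$
terminals.
By Lemma~\ref{le:routes} and Theorem~\ref{th:test}, the function
\texttt{test} decides reachability in $B-F$ between terminals.
A path between terminals in the current graph is composed of pending
edges and such paths.

We therefore search the set of terminals.
When scanning a terminal $u$, we follow its pending edges, and we call
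$\texttt{test}(u,v)$ for each terminal $v$ that has not been reached yet,
unless this call has already returned false in the current phase.
A negative result remains valid, since $F$ only grows.

There are at most $2k$ positive results per query and at most $4k^2$
negative results per phase.
All queries of a phase together thus take $\Ot(k^4)$ expected operations.

\begin{theorem}[Dynamic reachability]
\label{th:main}
Let $\epsilon>0$, and let $G$ be a simple digraph with $n$ vertices that
is planar and acyclic at all times.
After a setup in expected time $\Oh(n^{1+\epsilon})$, insertions of edges,
deletions of edges and reachability queries can be carried out online in
expected amortized time $\Oh(n^{3/7+\epsilon})$.
All answers are correct.
\end{theorem}
\begin{proof}
We charge the start of an epoch or a phase to the preceding one, or to
the setup.
Epochs, phases, updates and queries then contribute
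\begin{equation*}
  \Ot\Bigl(K^{\Oh(1)}\Bigl(\frac{n}{n^{4/7}}+\frac{n^{4/7}}{k}
  +n^{3/7}\Bigr)+k^3\Bigr)
  =\Ot\bigl(n^{3/7+\Oh(1/L)}\bigr)
\end{equation*}
per operation, and we choose $L$ sufficiently large.
Each randomized subroutine is always correct, uses fresh random bits, and
satisfies its bound for every valid input.
The estimate therefore also holds if operations depend on earlier answers.
\end{proof}

% ------------------------------------------------------------
\section{Conclusion and extensions}

The size of planar separators does not limit dynamic reachability in
acyclic graphs.
An outdated reachability relation is enough to guide the search through a
set of current paths, because each failure can only be bypassed along two
chains.
The result is asymptotic:
the powers of $\log n$ are large, mainly due to Lemma~\ref{le:patterns},
and we make no claim of practical efficiency.

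Two questions remain open.
\begin{itemize}
  \item If $B$ is strongly connected, the relation $\preceq$ carries no
    information about $B-F$, and levels and entries lose their meaning.
    An extension to all planar digraphs would have to follow the
    decomposition of strong components during a phase.
  \item If a query could be answered in $\Ot(k^c)$ amortized operations,
    the same balance would give the exponent $c/(2c+1)$.
    We have obtained $c=3$, and $c=1$ would give $1/3$.
    A subpolynomial bound seems to require a method that avoids
    recomputing the large separators in every phase.
\end{itemize}

\end{document}
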